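\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\li}{\operatorname{li}}

\begin{document}
\title{On the growth of the number of sign changes of $\psi(x)-x$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11M26, 11N05, 42A75}
\keywords{Prime number theorem; sign changes; Riemann zeta-function;
linear relations between ordinates; Landau's formula.}

\begin{abstract}
The known lower bounds for the number $V(T)$ of sign changes of
$\psi(x)-x$ up to $T$ are of order $\log T$. Assuming the Riemann
Hypothesis, we prove that
\[
\lim_{T\to\infty}\frac{V(T)}{\log T}=\infty,
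\]
provided that the first ordinate $\gamma_0$ is not a rational linear
combination of the differences $\gamma_n-\gamma_0$. For the error term
twisted by $\cos(\tau\log n)$ the Riemann Hypothesis alone gives the same
conclusion for all but countably many $\tau$, and at least
$(\log T)^{41/40}$ sign changes for almost all $\tau$. The main tool is a
power lower bound for the mean modulus of an exponential sum over the
zeros, valid whatever linear relations they may satisfy.
\end{abstract}
\maketitle

\section{Introduction}

Write $V(T)$ for the number of times $\psi(x)-x$ changes sign as $x$ runs
from $1$ to $T$, where $\psi$ is Chebyshev's function. List the positive
ordinates of the non-trivial zeros of $\zeta(s)$, with multiplicity, as
$\gamma_0\leq\gamma_1\leq\dots$ Our aim is to pass beyond the logarithmic
order of growth of $V(T)$.

\begin{thm}\label{thm:main}
Assume the Riemann Hypothesis, and suppose that
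\begin{equation}\label{eq:B}
\gamma_0\notin\operatorname{span}_{\mathbb Q}\{\gamma_n-\gamma_0:n\geq1\}.
\end{equation}
Then
\[
\lim_{T\to\infty}\frac{V(T)}{\log T}=\infty .
\]
\end{thm}

Littlewood showed that $V(T)$ is unbounded, and P\'olya~\cite{Polya} that
$\limsup V(T)/\log T$ is positive. Later work has centred on
$\kappa_0=\liminf V(T)/\log T$. Ingham~\cite{Ingham36} obtained
$\kappa_0>0$ conditionally. Kaczorowski~\cite{K84,K85} removed the
condition and reached $\kappa_0\geq\gamma_0/\pi$. He then found a way to
add a small constant to this bound by counting zeros of a
$k$-function~\cite{K91}. Morrill, Platt and Trudgian~\cite{MPT} showed that
one may add $1.867\cdot10^{-30}$, and Grze\'skowiak, Kaczorowski,
Pa\'nkowski and Radziejewski~\cite{GKPR} that one may add $1/60$. The true
order of $V(T)$ is believed to be about $\sqrt T$. Proving
$\kappa_0=\infty$, even under the Riemann Hypothesis (RH), is the last of
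three targets set by Martin in~\cite[Problem \#17]{List}.

Theorem~\ref{thm:main} reaches this target at the price of one
independence condition. Condition~\eqref{eq:B} says that
$\sum m_n\gamma_n=0$, with finitely many non-zero integers $m_n$, implies
$\sum m_n=0$. This is far less than the linear independence conjecture. It
permits multiple zeros and infinite arithmetic progressions of ordinates,
and it is compatible with all the ordinates lying in a two-dimensional
space over $\mathbb Q$. If RH fails, then
$\kappa_0\geq3\cdot10^{12}/\pi$ by \cite[Theorem 2]{K85} and~\cite{PT}, as
noted in~\cite{GKPR}. Hence \eqref{eq:B} by itself implies this bound.

We are not able to remove \eqref{eq:B} from Theorem~\ref{thm:main}, and we
do not improve the unconditional bound for $\kappa_0$. No independence
hypothesis is needed, however, once $\psi(x)-x$ is placed in a family. For
$\tau\in\mathbb R$ let
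\begin{align*}
\Delta(x,\tau)&=\sum_{n\leq x}\Lambda(n)\cos(\tau\log n)
 -\int_0^x\cos(\tau\log t)\,dt,\\
\Delta^*(x,\tau)&=\sum_{p\leq x}\cos(\tau\log p)
 -\mathrm{p.v.}\!\int_0^x\frac{\cos(\tau\log t)}{\log t}\,dt .
\end{align*}
These are the real parts of the error terms in the prime number theorem
for the character $n^{i\tau}$. At $\tau=0$ they equal $\psi(x)-x$ and
$\pi(x)-\li(x)$. Let $V(T,\tau)$ and $V^*(T,\tau)$ count their sign
changes in $[2,T]$.

\begin{thm}\label{thm:family}
Assume the Riemann Hypothesis.
\begin{enumerate}
\item[$(i)$] For all but countably many $\tau$, both $V(T,\tau)/\log T$
and $V^*(T,\tau)/\log T$ tend to infinity. A bounded interval contains only
finitely many exceptional $\tau$ outside
$\Gamma=\operatorname{span}_{\mathbb Q}\{\gamma_n:n\geq0\}$.
\item[$(ii)$] For almost all $\tau$ and all $T\geq T_0(\tau)$, both
$V(T,\tau)$ and $V^*(T,\tau)$ are at least $(\log T)^{41/40}$.
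\item[$(iii)$] For every $C>0$ there is a real $c$ such that
$\psi(x)-x-c\sqrt x$ has at least $C\log T$ sign changes in $[1,T]$ for
all large $T$.
\end{enumerate}
\end{thm}

Hypotheses that allow some relations between the ordinates go back to
Ingham~\cite{Ingham42}. They were developed for prime number races by
Martin and Ng~\cite{MN} and by Devin~\cite{Devin}. Following~\cite{MN},
call $\gamma_n$ \emph{self-sufficient} if it is not a rational linear
combination of the $\gamma_m$ with $m\neq n$. A simpler argument, a
discrete form of the Kac--Rice method, gives the following complement. It
covers $\pi(x)-\li(x)$ itself, for which the known lower
bound~\cite{K85} is again of order $\log T$.

\begin{thm}\label{thm:self}
Assume the Riemann Hypothesis, and suppose that infinitely many $\gamma_n$
are self-sufficient. Then $V(T)/\log T$ and $V^*(T,0)/\log T$ tend to
infinity.
\end{thm}

We now describe the method behind Theorems~\ref{thm:main}
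and~\ref{thm:family}. From here on RH is assumed. The zeros are
$\rho=\frac12+i\gamma$, and $\sum_\gamma$ runs over ordinates of both
signs, with multiplicity. We put $\widehat g(t)=\int g(u)e^{-itu}\,du$.
We fix a compact interval $I\ni0$ with integer endpoints. Implied constants
may depend on $I$ and on the auxiliary smooth functions, which are fixed
once and for all. The parameter $H$ is large in terms of these data, and
\[
\cL=\log H,\qquad \varepsilon=10^{-3},\qquad
h=H^{\varepsilon-1},\qquad \eta=H^{-9/10}.
\]
Let $k\in C_c^\infty(-\frac12,\frac12)$ be even and non-negative with
$\int k=1$, and put $k_H(u)=Hk(Hu)$. Note that
$\widehat k(t)\geq\cos1>\frac12$ for $|t|\leq2$. The convolution of
$e^{-u/2}(\psi(e^u)-e^u)$ with $k_H$ is close to the real part of
\[
F(u)=-2\sum_{\gamma>0}\widehat k(\gamma/H)\frac{e^{i\gamma u}}{\rho},
\]
a smoothed boundary value of the $k$-function used in
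\cite{K91,MPT,GKPR}. Those papers estimate the net winding of the
$k$-function about $0$. We use two different ideas:
\begin{itemize}
\item[$(i)$] we count crossings of a line through $0$ in both directions,
and average over the line, so that small rapid oscillations contribute,
cf.~Proposition~\ref{prop:suff} and Lemma~\ref{lem:arc};
\item[$(ii)$] we use the primes to show that such oscillations are
abundant, whatever the additive structure of the ordinates,
cf.~Theorem~\ref{thm:L1}.
\end{itemize}

Let $\chi(y)$ be $0$ for $y\leq1$, $y-1$ for $1\leq y\leq2$, and $1$ for
$y\geq2$. For a bounded continuous $W:\mathbb R\to\mathbb C$ put
\begin{gather*}
M(u,\theta)=\max_{|s|\leq h}\Re\bigl(e^{i\theta}W(u+s)\bigr),\\
\Xi_W(u,\theta)=\chi\bigl(\eta^{-1}\min(M(u,\theta),M(u,\theta+\pi))\bigr),
\qquad
\overline\Xi_W(u)=\frac1{2\pi}\int_0^{2\pi}\Xi_W(u,\theta)\,d\theta .
\end{gather*}
Thus $\Xi_W(u,\theta)>0$ means that $\Re(e^{i\theta}W)$ takes values above
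$\eta$ and below $-\eta$ on $[u-h,u+h]$.

\begin{prop}\label{prop:suff}
Let $\tau\in I$, let $W$ be continuous with $\sup|W|\ll\cL^2$, and let $f$
be a real, locally integrable function on $[1,\infty)$ such that
\begin{equation}\label{eq:approx}
(f*k_H)(u)=\Re\bigl(e^{i\tau u}W(u)\bigr)+O(\cL^2/H),\qquad u\geq H.
\end{equation}
Then for $U>0$ the number of sign changes of $f$ in $[1,U+1]$ is at least
\[
\frac1{4h}\Bigl(\int_0^U\Xi_W(u,\tau u)\,du-H-1\Bigr).
\]
\end{prop}

Condition~\eqref{eq:B}, or a generic choice of $\tau$, serves only to
replace the last integrand by $\overline\Xi_W(u)$. To detect oscillations
we fix $w\in C_c^\infty(1,2)$ with $w\geq0$ and $\int w^2=1$, and set
\[
D(u)=\sum_\gamma w(\gamma/H)e^{i\gamma u}.
\]

\begin{thm}\label{thm:L1}
Assume the Riemann Hypothesis. For all large $H$ and all $U\geq H$ we have
\[
\frac1U\int_0^U|D(u)|\,du\geq H^{1/9}.
\]
\end{thm}

For arbitrary frequencies one cannot expect more than the logarithmic
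bound of Littlewood's conjecture~\cite{Konyagin,MPS}, since the sum may be
concentrated in a few tall peaks. For the zeros of $\zeta(s)$ this is ruled
out by Landau's formula. It forces the autocorrelation of $D$ to be large,
on average, at the logarithms of the primes, and these are too numerous to
be the differences of a few peaks. The exponents $1/9$ and $41/40$ have not
been optimized.

We use freely that $[t,t+1]$ contains $O(\log(|t|+2))$ ordinates, as well
as the standard bound
\begin{equation}\label{eq:local}
\int_y^{y+1}\Bigl|\sum_\gamma c_\gamma e^{i\gamma u}\Bigr|^2du
\ll\sum_{n\in\mathbb Z}\Bigl(\sum_{n\leq\gamma<n+1}|c_\gamma|\Bigr)^2,
\qquad y\in\mathbb R,
\end{equation}
which follows on majorizing the interval by a Fej\'er kernel.

\section{A sufficient condition for sign changes}

We begin with Proposition~\ref{prop:suff}. Lemma~\ref{lem:explicit} then
verifies its hypotheses for our error terms, and Lemma~\ref{lem:arc} bounds
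$\overline\Xi_W$ from below in terms of $D$.

\begin{proof}[Proof of Proposition~\ref{prop:suff}]
Let $Z$ be the set of $u\in[H+1,U]$ with $\Xi_W(u,\tau u)>0$. As
$0\leq\Xi_W\leq1$, its measure $|Z|$ is at least
$\int_0^U\Xi_W(u,\tau u)\,du-H-1$. For $u\in Z$ and $|s|\leq h$ we have
\[
(f*k_H)(u+s)=\Re\bigl(e^{i\tau u}W(u+s)\bigr)+O(h\cL^2),
\]
and $h\cL^2=o(\eta)$. Hence $f*k_H$ takes both signs on $[u-h,u+h]$. Since
$k_H\geq0$ is supported in $(-h,h)$, the function $f$ takes both signs on
$(u-2h,u+2h)$. Some coset of $4h\mathbb Z$ contains at least $|Z|/(4h)$
points of $Z$, and the corresponding intervals are disjoint.
\end{proof}

We treat $\Delta$ and $\Delta^*$ together. Let either
\begin{equation}\label{eq:f}
b=0,\quad f(u)=e^{-u/2}\Delta(e^u,\tau),\qquad\text{or}\qquad
b=1,\quad f(u)=ue^{-u/2}\Delta^*(e^u,\tau),
\end{equation}
and put
\[
W_\tau(u)=-\frac b{1+2i\tau}
 -\sum_\gamma\widehat k(\gamma/H)\frac{e^{i\gamma u}}{\rho+i\tau}.
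\]
The series for $F$ and for $W_\tau$, $\tau\in I$, converge absolutely and
are $O(\cL^2)$. By the symmetry $\gamma\mapsto-\gamma$,
\begin{align}
\Re W_\tau(u)&=-\frac b{1+4\tau^2}
 -\sum_\gamma\widehat k(\gamma/H)\frac{\rho\,e^{i\gamma u}}{\rho^2+\tau^2},
 \label{eq:Re}\\
\Im W_\tau(u)&=\frac{2b\tau}{1+4\tau^2}
 +\tau\sum_\gamma\widehat k(\gamma/H)\frac{e^{i\gamma u}}{\rho^2+\tau^2}.
 \label{eq:Im}
\end{align}

\begin{lem}\label{lem:explicit}
Let $\tau\in I$ and let $b,f$ be as in~\eqref{eq:f}. For $u\geq1$ with
$e^u\notin\mathbb Z$ we have
\begin{equation}\label{eq:explicit}
f(u)=-\Re\Bigl(e^{i\tau u}\Bigl(\frac b{1+2i\tau}
 +\sum_\gamma\frac{e^{i\gamma u}}{\rho+i\tau}\Bigr)\Bigr)+O(1/u).
\end{equation}
Moreover \eqref{eq:approx} holds with $W=W_\sigma$ for every $\sigma\in I$
with $|\sigma-\tau|\leq1/H$. If $\tau=b=0$, it also holds with $W=F$.
\end{lem}

\begin{proof}
The explicit formula for $\psi$ \cite[Theorem 12.5]{MV} and partial
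summation give, for non-integral $x\geq2$,
\[
R(x):=\sum_{n\leq x}\Lambda(n)n^{i\tau}-\frac{x^{1+i\tau}}{1+i\tau}
=-\sum_\gamma\frac{x^{\rho+i\tau}}{\rho+i\tau}+O(1).
\]
The symmetric partial sums converge boundedly on compact sets. This proves
\eqref{eq:explicit} for $b=0$, and shows that
$\int_2^xR(t)\,dt/t\ll\sqrt x$. Integrating by parts twice we get
\[
\sum_{2\leq n\leq x}\frac{\Lambda(n)n^{i\tau}}{\log n}
-\int_2^x\frac{t^{i\tau}}{\log t}\,dt
=\frac{R(x)}{\log x}+O\Bigl(\frac{\sqrt x}{\log^2x}\Bigr).
\]
By the prime number theorem the squares of primes contribute
$x^{1/2+i\tau}/((1+2i\tau)\log x)$ to the sum, with the same error. Higher
powers are negligible. This proves \eqref{eq:explicit} for $b=1$.

Convolution with $k_H$ multiplies $e^{i(\gamma+\tau)u}$ by
\[
\widehat k\Bigl(\frac{\gamma+\tau}H\Bigr)
=\widehat k(\gamma/H)+O\Bigl(\frac1{H+|\gamma|}\Bigr),
\]
and $e^{i\tau u}$ by $1+O(1/H)$. This gives \eqref{eq:approx} with
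$W=W_\tau$. Finally $W_\sigma-W_\tau\ll|\sigma-\tau|$, and $\Re F=W_0$
when $b=0$.
\end{proof}

\begin{lem}\label{lem:arc}
Suppose that $|D(u)|\geq\frac12H^{1/9}$, and that either
\begin{enumerate}
\item[$(i)$] $W=F$, or
\item[$(ii)$] $W$ is $W_0+i$ or $W_\tau$ with $\tau\in I$, and
$|\Im W(u)|\geq H^{-\varepsilon}$.
\end{enumerate}
Then $\overline\Xi_W(u)\gg H^{-1-\varepsilon}\cL^{-4}|D(u)|$.
\end{lem}

\begin{proof}
Write $\osc g$ for the oscillation of a real function $g$ on $[u-h,u+h]$.
We first show that
\begin{equation}\label{eq:osc}
\osc g\gg|D(u)|/H
\end{equation}
when $g=\Re(e^{i\theta}F)$ or $g=\Re W_\tau$, uniformly in $\theta$ and
$\tau\in I$. In the series for $g$, the term with a positive frequency
$\gamma$ is $\alpha(\gamma)e^{i\gamma u}$, where
\[
\alpha(t)=-\frac{e^{i\theta}\,\widehat k(t/H)}{\frac12+it}
\qquad\text{or}\qquad
\alpha(t)=-\frac{(\frac12+it)\,\widehat k(t/H)}{(\frac12+it)^2+\tau^2},
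\]
cf.~\eqref{eq:Re}. Define $\ell$ by $\widehat\ell(t)=w(t/H)/\alpha(t)$ on
$[H,2H]$ and $\widehat\ell=0$ elsewhere. The $j$th derivative of
$\widehat\ell$ is $O_j(H^{1-j})$, so $\ell(s)\ll_jH^2(1+H|s|)^{-j}$ for
every $j$. Also $\int\ell=0$ and $D=g*\ell$. Therefore
\[
D(u)=\int\bigl(g(u-s)-g(u)\bigr)\ell(s)\,ds\ll H\osc g+1,
\]
where the range $|s|>h$ was estimated using $g\ll\cL^2$ and
$Hh=H^\varepsilon$. This proves~\eqref{eq:osc}.

The continuous function $M(u,\theta)-M(u,\theta+\pi)$ is replaced by its
negative when $\theta$ increases by $\pi$. Hence there is a $\theta_0$ with
\[
M(u,\theta_0)=M(u,\theta_0+\pi)=a,\qquad\text{where }
2a=\osc\Re(e^{i\theta_0}W).
\]
We claim that
\begin{equation}\label{eq:a}
a\gg H^{-1-\varepsilon}\cL^{-2}|D(u)|.
\end{equation}
In case $(i)$ this follows from~\eqref{eq:osc}. In case $(ii)$ write
$W=X+iY$. By \eqref{eq:Im} we have $Y'\ll\cL^2$, so $\osc Y\ll h\cL^2$. The
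function $X\cos\theta_0-Y\sin\theta_0$ vanishes at some point of
$[u-h,u+h]$. At that point
$|\cos\theta_0|=|Y|/|W|\gg H^{-\varepsilon}\cL^{-2}$. Now
\[
2a\geq|\cos\theta_0|\osc X-\osc Y .
\]
By \eqref{eq:osc} the first term on the right is
$\gg H^{-1-\varepsilon}\cL^{-2}|D(u)|\gg H^{-8/9-\varepsilon}\cL^{-2}$. It
dominates the second term, and \eqref{eq:a} follows.

Since $\frac89+\varepsilon<\frac9{10}$, \eqref{eq:a} implies $a\geq4\eta$.
The function $M(u,\cdot)$ is Lipschitz with constant $\sup|W|$. Hence
$\Xi_W(u,\theta)=1$ for $|\theta-\theta_0|\leq a/(2\sup|W|)$, and so
$\overline\Xi_W(u)\gg a\cL^{-2}$.
\end{proof}

\section{Equidistribution results}

Lemmas~\ref{lem:KW} and~\ref{lem:variance} compare $\Xi_W(u,\tau u)$ with
$\overline\Xi_W(u)$, first in the limit and then in mean square over
$\tau$. Lemma~\ref{lem:small} shows that the condition on $\Im W_\tau$ in
Lemma~\ref{lem:arc} fails for few $\tau$. We write
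$\fM(g)=\lim_{U\to\infty}U^{-1}\int_0^Ug(u)\,du$.

\begin{lem}\label{lem:KW}
Let $W$ be one of $F$, $W_\tau$, $W_0+i$. The mean values
$\fM(\Xi_W(u,\theta))$ exist, and their average over $\theta$ is
$\fM(\overline\Xi_W)$. Moreover:
\begin{enumerate}
\item[$(i)$] if \eqref{eq:B} holds, then
$\fM(\Xi_F(u,0))=\fM(\overline\Xi_F)$;
\item[$(ii)$] if $\tau\notin\Gamma$, then
$\fM(\Xi_{W_\tau}(u,\tau u))=\fM(\overline\Xi_{W_\tau})$.
\end{enumerate}
\end{lem}

\begin{proof}
This is the argument of Kronecker and Weyl. The series for $W$ converges
absolutely, so $\Xi_W(u,\theta)$ is the value of a continuous function on
the infinite torus at
$(e^{i\theta},e^{i\gamma_0u},e^{i\gamma_1u},\dots)$. By the
Stone--Weierstrass theorem it is a uniform limit of linear combinations of
the functions
\[
\exp\Bigl(im\theta+iu\sum_nm_n\gamma_n\Bigr),\qquad m,m_n\in\mathbb Z,
\]
with finitely many $m_n\neq0$. It suffices to check the assertions for
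these functions. The first assertion is then clear. Part $(ii)$ holds
because $m\tau+\sum m_n\gamma_n=0$ forces $m=0$.

When $W=F$, the function $\Xi_F(u,\theta)$ depends continuously on
$(e^{i(\theta+\gamma_nu)})_{n\geq0}$ alone, so we only need the functions
with $m=\sum m_n$. By \eqref{eq:B}, each of them either has mean value $0$
for every $\theta$ or is identically $1$. This proves $(i)$.
\end{proof}

\begin{lem}\label{lem:variance}
Let $W$ be continuous with $\sup|W|\ll\cL^2$. Then for $U>0$
\[
\int_{-\infty}^{\infty}\Bigl|\int_0^U
\bigl(\Xi_W(u,\tau u)-\overline\Xi_W(u)\bigr)du\Bigr|^2d\tau\ll U\cL .
\]
\end{lem}

\begin{proof}
Write $\Xi_W(u,\theta)=\sum_mc_m(u)e^{im\theta}$, so that
$c_0=\overline\Xi_W$. This function of $\theta$ is bounded by $1$ and is
Lipschitz with constant $\eta^{-1}\sup|W|\leq H$. Hence
$\sum_m(1+m^2/H^2)|c_m(u)|^2\leq2$. By Minkowski's inequality, Plancherel's
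theorem and Cauchy's inequality, the integral is at most
\[
\Bigl(\sum_{m\neq0}\Bigl(\frac{2\pi}{|m|}\int_0^U|c_m(u)|^2du\Bigr)^{1/2}
\Bigr)^2\leq2U\sum_{m\neq0}\frac{2\pi}{|m|(1+m^2/H^2)}\ll U\cL.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:small}
There is an integer $r\geq1$, depending only on $I$, such that for all
large $H$ and all real $u$ the set
$\{\tau\in I:|\Im W_\tau(u)|<H^{-\varepsilon}\}$ is covered by $r$
intervals of length $O(H^{-\varepsilon/r})$.
\end{lem}

\begin{proof}
By \eqref{eq:Im}, the function $\tau\mapsto\Im W_\tau(u)$ belongs to the
family
\[
Y(\tau)=\frac{2b\tau}{1+4\tau^2}
 +\tau\sum_\gamma\frac{c_\gamma}{\rho^2+\tau^2},
\qquad b\in\{0,1\},\quad|c_\gamma|\leq1,\quad|c_{\gamma_0}|\geq\tfrac12 .
\]
Its members are holomorphic for $|\Im\tau|<\frac12$. Since
$\sum|\rho|^{-2}<\infty$, the family is compact under locally uniform
convergence in this strip. No member vanishes identically: each continues
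meromorphically to $\mathbb C$, and has a pole at
$\tau=i(\frac12+i\gamma_0)$ because the first zero is simple.

Given a member $Y_0$, surround $I$ by a rectangle in the strip whose
boundary avoids the zeros of $Y_0$. All $Y$ close to $Y_0$ are uniformly
bounded away from $0$ on this boundary. By Rouch\'e's theorem they have the
same number of zeros $z_1,\dots,z_d$ inside. The minimum principle, applied
to $Y(\tau)/\prod_j(\tau-z_j)$, gives
$|Y(\tau)|\gg\prod_j|\tau-z_j|$ on $I$. By compactness this holds uniformly
over the family, with $d\leq r$ for some $r$. Thus, for large $H$, every
$\tau\in I$ with $|Y(\tau)|<H^{-\varepsilon}$ lies within
$O(H^{-\varepsilon/r})$ of some $z_j$.
\end{proof}

\section{The mean modulus of a sum over the zeros}

Here we prove Theorem~\ref{thm:L1}. Put $w_\gamma=w(\gamma/H)$ and
$N=H\cL/(2\pi)$, so that $\sum w_\gamma^2\sim N$. The symbols $o$ and
$\sim$ refer to $H\to\infty$. Let $L=\frac9{10}\cL$ and
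\[
K(t)=\Bigl(\frac{\sin(Lt/2)}{Lt/2}\Bigr)^2,\qquad
a_n=\frac2L\frac{\Lambda(n)}{\sqrt n}\Bigl(1-\frac{\log n}L\Bigr)
\quad(n\leq e^L).
\]
Then $0\leq a_n\leq2/\sqrt n$ and $\sum a_n^2\ll1$. Set
\[
P(t)=-\sum_{n\leq e^{L/2}}a_n\cos(t\log n),\qquad
Q(t)=-\sum_{e^{L/2}<n\leq e^L}a_n\cos(t\log n).
\]

We need two known formulae. The first is that of Guinand and Weil,
cf.~\cite[Lemma 1]{GG}. If $g$ is entire, real on $\mathbb R$, and
$O((1+|z|)^{-2})$ for $|\Im z|\leq1$, then
\begin{align*}
\sum_\gamma g(\gamma)={}&g(\tfrac i2)+g(-\tfrac i2)
+\frac1{2\pi}\int g(y)\Bigl(\Re\frac{\Gamma'}{\Gamma}
\Bigl(\frac14+\frac{iy}2\Bigr)-\log\pi\Bigr)dy\\
&-\frac1{2\pi}\sum_n\frac{\Lambda(n)}{\sqrt n}
\bigl(\widehat g(\log n)+\widehat g(-\log n)\bigr),
\end{align*}
where $\Gamma'/\Gamma$ is the digamma function. We take $g(z)=K(z-t)$.
Since $\widehat K(y)=\frac{2\pi}L\max(0,1-|y|/L)$, Stirling's formula gives
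\begin{equation}\label{eq:Weil}
\sum_\gamma K(\gamma-t)=\frac{10}9+P(t)+Q(t)+o(1),\qquad H\leq t\leq2H.
\end{equation}

The second is Gonek's uniform version of Landau's formula
\cite[Theorem 1]{Gonek}. For $x,T>1$,
\begin{align*}
\sum_{0<\gamma\leq T}x^\rho=-\frac T{2\pi}\Lambda(x)
&+O\bigl(x\log(2xT)\log\log(3x)\bigr)\\
&+O\Bigl(\log x\min\Bigl(T,\frac x{\langle x\rangle}\Bigr)
+\log(2T)\min\Bigl(T,\frac1{\log x}\Bigr)\Bigr).
\end{align*}
Here $\langle x\rangle$ is the distance from $x$ to the nearest prime power
other than $x$, and $\Lambda(x)=0$ for non-integral $x$. For $x=m/n$ with
integers $1\leq n<m\leq H$ we have $\langle x\rangle\geq1/n$ and
$\log x\geq1/m$. Partial summation therefore gives
\begin{equation}\label{eq:Landau}
\sum_\gamma w_\gamma^2\Bigl(\frac mn\Bigr)^{i\gamma}
=-\frac H{2\pi}\frac{\Lambda(m/n)}{\sqrt{m/n}}+O(\sqrt{mn}\,\cL^2).
\end{equation}

In the autocorrelation of $D$, multiple or very close zeros receive an
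extra weight $\mu_\gamma$, and \eqref{eq:Landau} does not apply directly.
The next lemma handles these weights. It rests on the positivity of the
Fej\'er kernel, as does Montgomery's treatment of multiple
zeros~\cite{Montgomery}.

\begin{lem}\label{lem:weights}
Suppose that $1\leq\mu_\gamma\leq\sum_{\gamma'}K(\gamma'-\gamma)+o(1)$,
uniformly for $H<\gamma<2H$. Then for large $H$
\[
\sum_\gamma w_\gamma^2\mu_\gamma Q(\gamma)\geq N/20 .
\]
\end{lem}

\begin{proof}
By \eqref{eq:Landau} and
$\sum_{n\leq x}\Lambda(n)^2/n\sim\frac12\log^2x$ we have
\[
\sum_\gamma w_\gamma^2Q(\gamma)
=\frac H{2\pi}\sum_{e^{L/2}<n\leq e^L}\frac{a_n\Lambda(n)}{\sqrt n}
+O(e^L\cL^2)\sim\frac{HL}{\pi}\int_{1/2}^1y(1-y)\,dy=\frac{3N}{20}.
\]
Next we use $P(\gamma)^2\leq|\sum_{n\leq e^{L/2}}a_nn^{i\gamma}|^2$ and
expand the square. In the off-diagonal terms the main terms of
\eqref{eq:Landau} are non-positive, and the errors add up to
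$O(e^L\cL^2)=o(N)$. Since
\[
\sum_{n\leq e^{L/2}}a_n^2\sim4\int_0^{1/2}y(1-y)^2dy=\frac{11}{48},
\]
we obtain $\sum w_\gamma^2P(\gamma)^2\leq N/4$.

By \eqref{eq:Weil} and the hypothesis,
$Q(\gamma)\geq(\mu_\gamma-1)-(\frac18+|P(\gamma)|)$. We multiply by
$\mu_\gamma-1\geq0$ and use $y(y-z)\geq-z^2/4$ to get
\[
\mu_\gamma Q(\gamma)\geq Q(\gamma)
-\tfrac14\bigl(\tfrac18+|P(\gamma)|\bigr)^2.
\]
By Minkowski's inequality, the sum in the lemma is at least
\[
\Bigl(\frac3{20}-\frac14\Bigl(\frac18+\frac12\Bigr)^2+o(1)\Bigr)N
>\frac N{20}.\qedhere
\]
\end{proof}

\subsection*{Proof of Theorem~\ref{thm:L1}}

Fix a real even $\phi\in C_c^\infty(-1,1)$ with $\widehat\phi\geq0$ and
$\int\phi^2=1$. The Fourier transform $\Phi$ of $\phi^2$ decays rapidly and
satisfies $0\leq\Phi\leq\Phi(0)=1$. Put $v(u)=\phi(u/U)D(u)$ and
\[
J=\frac1{2\pi}\int Q(t)|\widehat v(t)|^2dt
=-\sum_{e^{L/2}<n\leq e^L}a_n\,\Re\int v(u+\log n)\overline{v(u)}\,du .
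\]

We first bound $J$ from below. By \eqref{eq:local}, the integral of
$|D|^2$ over any unit interval is $O(H\cL^2)$. Also
$\sum a_n\ll H^{1/2}$. Hence replacing $\phi((u+\log n)/U)$ by $\phi(u/U)$
changes $J$ by $O(H^{3/2}\cL^3)=o(UN)$, and
\[
J=U\sum_{\gamma,\gamma'}w_\gamma w_{\gamma'}Q(\gamma)
\Phi\bigl(U(\gamma-\gamma')\bigr)+o(UN).
\]
As $w_{\gamma'}-w_\gamma\ll|\gamma-\gamma'|/H$, we may replace
$w_{\gamma'}$ by $w_\gamma$ at a cost of $O(NH^{-1/2}\cL)$. The double sum
then becomes $\sum w_\gamma^2\mu_\gamma Q(\gamma)$, with
\[
\mu_\gamma=\sum_{\gamma'}\Phi\bigl(U(\gamma-\gamma')\bigr)\geq1 .
\]
For $H<\gamma<2H$, the terms with $|\gamma-\gamma'|>H^{-1/2}$ contribute
$o(1)$ to $\mu_\gamma$, because $U\geq H$. For the remaining $O(\cL)$ terms
we have $K(\gamma'-\gamma)=1+O(\cL^2/H)$. So Lemma~\ref{lem:weights}
applies, and
\begin{equation}\label{eq:J}
J\gg UH\cL .
\end{equation}

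Now we cut $v$ into pieces. Fix $\beta\in C_c^\infty(-1,1)$ with
$\beta\geq0$ and $\sum_{j\in\mathbb Z}\beta(u-j)=1$, and put
$v_j(u)=\beta(u-j)v(u)$. Only $O(U)$ of these functions are non-zero, and
\[
J=\sum_{j,l}J_{jl},\qquad
J_{jl}=\frac1{2\pi}\int Q(t)\widehat v_j(t)\overline{\widehat v_l(t)}\,dt .
\]
The frequencies of $Q$ lie in $[-L,L]$, so $J_{jl}=0$ for $|j-l|>L+2$. For
every $B\geq2$ we have
\[
\widehat v_j(t)\ll_B\sum_{H<\gamma<2H}(1+|t-\gamma|)^{-B}.
\]
This is $O(\cL)$ for all $t$, and $O((H+|t|)^{-5})$ outside $[H/2,3H]$. The
mean value theorem for Dirichlet polynomials \cite[Theorem 9.1]{IK} gives
$\int_{H/2}^{3H}Q(t)^2dt\ll H\sum a_n^2\ll H$. Consequently
\begin{equation}\label{eq:first}
J_{jl}\ll H\cL^2 .
\end{equation}

For a second bound fix $\omega\in C_c^\infty(\mathbb R)$ equal to $1$ on
$[\frac12,3]$. Inserting the factor $\omega(t/H)$ in the integral changes
$J_{jl}$ by $O(1)$. The Fourier transform of $Q(t)\omega(t/H)$ at any real
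$y$ is
\[
\ll H\sum_{e^{L/2}<n\leq e^L}a_n
\bigl(1+H\bigl||y|-\log n\bigr|\bigr)^{-2}\ll He^{-L/4},
\]
because $a_n\leq2e^{-L/4}$ and the numbers $\log n$ are at least $1/H$
apart. Therefore
\begin{equation}\label{eq:second}
J_{jl}\ll He^{-L/4}\|v_j\|_1\|v_l\|_1+1 .
\end{equation}

Let $n^*$ be the number of $j$ with $\|v_j\|_1>e^{L/8}/\cL$. We use
\eqref{eq:first} for the pairs that involve such an index, and
\eqref{eq:second} for the other pairs. This gives
\[
J\ll n^*H\cL^3+UH/\cL .
\]
Comparison with \eqref{eq:J} shows that $n^*\gg U\cL^{-2}$. Since
$|D(-u)|=|D(u)|$,
\[
\int_0^U|D(u)|\,du\gg\|v\|_1=\sum_j\|v_j\|_1\gg UH^{9/80}\cL^{-3}.
\]
The theorem follows, as $\frac9{80}>\frac19$.\qed

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:family}}

For $U\geq H$ let $S=\{u\in[0,U]:|D(u)|\geq\frac12H^{1/9}\}$. By
Theorem~\ref{thm:L1},
\[
\int_S|D(u)|\,du\geq\tfrac12UH^{1/9}.
\]
Let $\nu$ be the probability measure on $S$ with density proportional to
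$|D|$. For $\tau\in I$ put
\[
q(\tau)=\nu\{u\in S:|\Im W_\tau(u)|<H^{-\varepsilon}\}.
\]
This quantity depends also on $H$, $U$ and $b$. Lemma~\ref{lem:arc} shows
that, for large $H$,
\begin{equation}\label{eq:mean}
\int_0^U\overline\Xi_W(u)\,du\geq UH^{-8/9-2\varepsilon}
\end{equation}
if $W=F$, if $W=W_0+i$, or if $W=W_\tau$ and $q(\tau)\leq\frac12$. Observe
that
\[
h^{-1}H^{-8/9-2\varepsilon}=H^\delta,\qquad\text{where }
\delta=\tfrac19-3\varepsilon>\tfrac1{10}.
\]

\subsection*{Proof of Theorem~\ref{thm:main}}

By \eqref{eq:mean} and Lemma~\ref{lem:KW}$(i)$ we have
$\fM(\Xi_F(u,0))\geq H^{-8/9-2\varepsilon}$. By Lemma~\ref{lem:explicit},
Proposition~\ref{prop:suff} applies with $\tau=0$, $W=F$ and
$f(u)=e^{-u/2}(\psi(e^u)-e^u)$. Taking $U=\log T-1$ and letting
$T\to\infty$, we get
\[
\liminf_{T\to\infty}\frac{V(T)}{\log T}\geq\frac14H^\delta .
\]
Here $H$ is arbitrarily large.\qed

\subsection*{Proof of Theorem~\ref{thm:family}}

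We write the proofs of $(i)$ and $(ii)$ for $V(T,\tau)$, with $b=0$. The
same proofs with $b=1$ apply to $V^*(T,\tau)$. It is enough to consider
$\tau\in I$.

$(i)$ Let $r$ be as in Lemma~\ref{lem:small}, and let
$\tau_1,\dots,\tau_{2r}$ be distinct points of $I\setminus\Gamma$. We show
that they cannot all be exceptional. For large $H$, none of the intervals
in Lemma~\ref{lem:small} contains two of these points. Hence
$\sum_jq(\tau_j)\leq r$, and for each $U\geq H$ there is a $j$ with
$q(\tau_j)\leq\frac12$.

With $H$ fixed, some $j$ occurs for arbitrarily large $U$. Put
$\tau=\tau_j$. The mean value $\fM(\overline\Xi_{W_\tau})$ exists, so by
\eqref{eq:mean} it is at least $H^{-8/9-2\varepsilon}$.
Lemma~\ref{lem:KW}$(ii)$, Lemma~\ref{lem:explicit} and
Proposition~\ref{prop:suff} now give
\[
\liminf_{T\to\infty}\frac{V(T,\tau_j)}{\log T}\geq\frac14H^\delta .
\]
Some $j$ occurs here for arbitrarily large $H$, and this $\tau_j$ is not
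exceptional. So $I\setminus\Gamma$ contains fewer than $2r$ exceptions.
Since $\Gamma$ is countable, $(i)$ follows.

$(ii)$ Let $H$ be a large power of $2$ and let $U=H^4$. Let $\sigma$ run
over $I\cap H^{-1}\mathbb Z$. By Lemma~\ref{lem:small},
\[
\sum_\sigma q(\sigma)\ll H^{1-\varepsilon/r}.
\]
Discard all $\tau$ within $1/H$ of some $\sigma$ with $q(\sigma)>\frac12$.
They form a set of measure $O(H^{-\varepsilon/r})$. For each of the $O(H)$
remaining $\sigma$, discard also those $\tau$ for which
\[
\int_0^U\Xi_{W_\sigma}(u,\tau u)\,du<\tfrac12UH^{-8/9-2\varepsilon}.
\]
By \eqref{eq:mean}, Lemma~\ref{lem:variance} and Chebyshev's inequality,
each such set has measure $\ll U\cL(U/H)^{-2}=\cL H^{-2}$. The total
discarded measure is $O(H^{-\varepsilon/r}+\cL/H)$, which is summable over
the powers of $2$. By the Borel--Cantelli lemma, almost every $\tau\in I$
is discarded for only finitely many $H$.

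Suppose $\tau$ is not discarded, and choose $\sigma$ with
$|\sigma-\tau|\leq1/H$. By Lemma~\ref{lem:explicit} we may apply
Proposition~\ref{prop:suff} with $W=W_\sigma$. We obtain
\[
V(e^{U+1},\tau)\gg UH^\delta=U^{1+\delta/4}.
\]
Consecutive values of $U$ have ratio $16$, the function $V(T,\tau)$ is
non-decreasing in $T$, and $\delta/4>\frac1{40}$. This proves $(ii)$.

$(iii)$ Let $b=0$ and $W=W_0+i$. By \eqref{eq:mean} and
Lemma~\ref{lem:KW}, there is a $\theta$ with
$\fM(\Xi_W(u,\theta))\geq H^{-8/9-2\varepsilon}$. Apply
Proposition~\ref{prop:suff} with $\tau=0$ to the functions $e^{i\theta}W$
and
\[
f(u)=e^{-u/2}(\psi(e^u)-e^u)\cos\theta-\sin\theta .
\]
For large $T$ it gives at least $\frac15H^\delta\log T$ sign changes of $f$
in $[1,\log T]$. In particular $\cos\theta\neq0$. It remains to choose $H$
with $H^\delta\geq5C$ and to put $c=\tan\theta$.\qed

\section{Proof of Theorem~\ref{thm:self}}

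Let $\tau=0$, let $b,f$ be as in~\eqref{eq:f}, and put
$E(u)=-\sum_\gamma e^{i\gamma u}/\rho$ and $E_H=E*k_H=\Re F$. By
\eqref{eq:explicit}, $f*k_H-(E_H-b)$ tends to $0$ as $u\to\infty$. Fix a
self-sufficient ordinate $\gamma^*$. The terms $\pm\gamma^*$ of $E$ add up
to $A\cos(\gamma^*u+\varphi)$, where $A=2/|\frac12+i\gamma^*|<1$. Let $G$
be the sum of the other terms and let $G_H=G*k_H$.

We first show that, for all large $H$, the set
$\{u>0:|G_H(u)-b|\leq A/2\}$ has lower density at least some $p>0$
independent of $H$. By Littlewood's theorem \cite[Theorem 15.11]{MV}, $G$
is unbounded above and below as $u\to\infty$. Its only discontinuities for
$u>0$ are upward jumps at the logarithms of prime powers. Hence there is an
interval $\mathcal J$, of positive length at most $1$, on which
$|G-b|<A/8$. By \eqref{eq:local}, both the partial sums of $G$ and the
functions $G_H$ tend to $G$ in $L^2(\mathcal J+y)$, uniformly in $y$. Fix a
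sufficiently long partial sum. It is a trigonometric polynomial, so its
almost periods $y$, to any fixed accuracy, are relatively dense. For such
$y$ and all large $H$, the mean square of $G_H-b$ on $\mathcal J+y$ is less
than $A^2/16$. Thus $|G_H-b|\leq A/2$ on at least three quarters of
$\mathcal J+y$, and the claim follows.

By the Kronecker--Weyl theorem, the orbit
$u\mapsto(e^{i\gamma_nu})_{n\geq0}$ is equidistributed in its closure in
the infinite torus, with respect to Haar measure. We regard $G_H(u)$,
$G_H(u+1/H)$, and likewise the values of $E_H$, as continuous random
variables on this closure. The coordinate of a self-sufficient ordinate is
uniformly distributed and is independent of all the other coordinates taken
together. The closed event $|G_H(u)-b|\leq A/2$ has probability at least
$p$.

Let $C\geq10$, and fix $n$ further self-sufficient ordinates. For large
$H$, their contributions to $H(G_H(u+1/H)-G_H(u))$ are independent
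variables $A_j\cos\theta_j$, with $1\leq A_j\leq2$ and $\theta_j$ uniform.
By the Berry--Esseen theorem, their sum lies in any given interval of
length $2C$ with probability $O(C/\sqrt n)$. We choose $n$ so that this is
at most $p/2$. Then, with probability at least $p/2$,
\begin{equation}\label{eq:event}
|G_H(u)-b|\leq A/2\qquad\text{and}\qquad|G_H(u+1/H)-G_H(u)|\geq C/H .
\end{equation}

This event does not involve the phase $\theta=\gamma^*u+\varphi$. Fix the
other coordinates so that \eqref{eq:event} holds. For every $\theta$ the
increment $E_H(u+1/H)-E_H(u)$ differs from that of $G_H$ by at most $2/H$.
So it has modulus at least $(C-2)/H$, and its sign does not depend on
$\theta$. As $\theta$ varies, the value
\[
E_H(u)-b=G_H(u)-b+A\,\widehat k(\gamma^*/H)\cos\theta
\]
sweeps over $[-A/4,A/4]$ with speed less than $1$. Hence, for large $H$,
\[
(E_H(u)-b)(E_H(u+1/H)-b)<0
\]
on a set of $\theta$ of measure at least $(C-2)/H$. This inequality
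therefore has probability at least $p(C-2)/(4\pi H)$.

It follows that, for some $\xi>0$, the open event that the product is less
than $-\xi$ has probability at least $pC/(32H)$. The corresponding set of
$u$ has at least this lower density. For all large $u$ in the set, $f*k_H$
has opposite signs at $u$ and $u+1/H$, so $f$ takes both signs on
$(u-1/H,u+2/H)$. As in the proof of Proposition~\ref{prop:suff}, $f$ has at
least $(pC/96+o(1))U$ sign changes in $[1,U]$ as $U\to\infty$. Since $p$ is
fixed and $C$ is arbitrary, the theorem is proved.\qed

\end{document}
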